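\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\G}{\Gamma}
\newcommand{\bG}{\overline\Gamma}
\newcommand{\I}{\mathrm i}
\newcommand{\ep}{\epsilon}
\newcommand{\word}[1]{|#1|_{\mathrm{word}}}

\begin{document}

\title[Symmetric walks and the Thurston measure class]{The Thurston measure class is harmonic\\ for a symmetric random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eskin and Rafi showed that a piecewise smooth measure in the Thurston class is stationary for a random walk on the mapping class group with an exponential Teichm\"uller moment. We show that the Thurston class contains hitting measures of \emph{symmetric} walks with such a moment, and that these are dense in total variation. We also extend the Eskin--Rafi theorem to H\"older densities and show that it fails for generic continuous ones. Our walks have full support and finite word moments of every order less than one, which is the largest possible range.
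\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Brownian path in the hyperbolic disk converges to a point of the circle, and the law of that point is in the Lebesgue class. Furstenberg \cite{Fur} found that a random walk on a lattice can reach the same measure class. Lyons and Sullivan \cite{LS} extended his method, and Ballmann and Ledrappier \cite{BL} showed that the walk can be made symmetric. We prove a symmetric version for the mapping class group, where no diffusion with the right hitting measure is known.

\subsection*{Hitting measures on the Thurston boundary}
Let $S$ have genus $g$ and $n$ punctures, with $3g-3+n>0$ and $(g,n)\ne(1,1)$. Write $\G$ for its mapping class group, $\cT$ for its Teichm\"uller space, and $\MF$ for the space of nonzero measured foliations, of dimension $w=6g-6+2n\ge2$. By Kaimanovich and Masur \cite{KM}, a non-elementary probability measure $\mu$ on $\G$ has a unique stationary probability measure $\nu=\mu*\nu$ on $\PMF$, and $\nu$ is the hitting measure of the walk.

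Let $\rho\colon\MF\to(0,\infty)$ be continuous and homogeneous of degree one. Projecting the Thurston measure of $\{\rho\le1\}$ to $\PMF$ and normalizing gives a probability measure $\nu_\rho$. We call $\rho$ \emph{H\"older} if it is locally H\"older in train-track coordinates. Eskin and Rafi \cite[Theorem~1.1]{ER} proved that, for piecewise smooth $\rho$, the measure $\nu_\rho$ is stationary for a non-elementary $\mu$ with an exponential moment in the Teichm\"uller metric.

\subsection*{Main theorems}
Our measures satisfy two moment conditions: for some $a>0$, every $P\in\cT$, and every $0<p<1$,
\begin{equation}\label{eq:moments}
\sum_{\gamma\in\G}\mu(\gamma)e^{a\,d_\cT(P,\gamma P)}<\infty,
\qquad
\sum_{\gamma\in\G}\mu(\gamma)\word{\gamma}^{\,p}<\infty .
\end{equation}

\begin{theorem}\label{thm:sym}
Let $\rho$ be H\"older and let $\delta>0$. There is a probability measure $\mu$ on $\G$ with full support, satisfying \eqref{eq:moments} and
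\[
\mu(\gamma)=\mu(\gamma^{-1})\qquad(\gamma\in\G),
\]
whose stationary measure $\nu$ is equivalent to $\nu_\rho$. The density $d\nu/d\nu_\rho$ is bounded, and it equals its maximum outside a set of $\nu_\rho$--measure less than $\delta$.
\end{theorem}

Thus every probability measure in the Thurston class is a limit, in total variation, of hitting measures of such walks. By \cite{KM}, the Thurston class on $\PMF$ is also the Poisson boundary of each of them. We do not obtain $\nu=\nu_\rho$ in Theorem~\ref{thm:sym}. Without symmetry we do.

\begin{theorem}\label{thm:exact}
For every H\"older $\rho$ there is a probability measure $\mu$ on $\G$ with full support, satisfying \eqref{eq:moments}, such that $\mu*\nu_\rho=\nu_\rho$.
\end{theorem}

\subsection*{Sharpness of the moment and regularity assumptions}
The range $p<1$ cannot be enlarged. Gadre, Maher and Tiozzo \cite{GMT} proved that a finite first word moment makes the hitting measure singular with respect to the Thurston class.

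Eskin and Rafi expected that piecewise smoothness could be relaxed \cite[Remark~1.2]{ER}. Theorem~\ref{thm:exact} confirms this. Continuity alone, however, gives no moment condition at all.

\begin{theorem}\label{thm:generic}
Let $\Phi\colon\G\to[0,\infty)$ have finite sublevel sets. For a residual set of continuous $\rho$, no non-elementary probability measure $\mu$ satisfies both $\mu*\nu_\rho=\nu_\rho$ and $\sum\mu(\gamma)\Phi(\gamma)<\infty$.
\end{theorem}

\subsection*{Historical remarks and prior work}
Connell and Muchnik \cite{CM} solved the inverse problem for hyperbolic spaces by writing the function $1$ as a positive sum of Radon--Nikodym derivatives. They left open whether their walks can be symmetric. Eskin and Rafi carried this method to $\cT$, using the Avila--Gou\"ezel--Yoccoz metric and large deviations on horospheres. Their construction does not provide symmetry either. We take two ideas from these papers: the remainder should decrease slowly from scale to scale, and the steps should have good statistics at every scale from their endpoint. We do not use their theorems.

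For hyperbolic groups, the class of the hitting measure is governed by the Green metric \cite{BHM}, and Cantrell, Mart\'inez-Granado and Reyes \cite{CMR} showed that Green metrics are dense among hyperbolic metrics. To control a measure class, approximation is not enough, and we prescribe the Green function exactly on a large set.

\subsection*{Outline of the proof}
We build a symmetric kernel $E(x,y)\asymp e^{-w\,d_\cT(xP,yP)}$ from intersection numbers, and a symmetric set $\Sigma\subset\G$ of good steps. For a small $\ep$ we then solve
\begin{equation}\label{eq:green}
\sum_{k\ge1}\mu^{*k}(\gamma)=\ep E(o,\gamma)\quad(\gamma\in\Sigma),
\qquad \mu(\gamma)=0\quad(\gamma\notin\Sigma),
\end{equation}
where $o$ is the identity. This has the form of Dempster's covariance selection problem \cite{Dem}. It is invariant under $\gamma\mapsto\gamma^{-1}$, so a uniqueness argument gives symmetry. The main task is to show that the solution is positive.

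Section~\ref{sec:walls} constructs walls in $\MF$. Their exact nesting is a form of the Markov property of train-track splitting, as in \cite{Ker85}, and Birkhoff's argument \cite{Bir} makes cross-ratios of $E$ contract across them. Section~\ref{sec:good} defines good pairs and shows that they can be spliced. Section~\ref{sec:cut} shows that they are frequent, using Yang's theorem on barriers \cite{Yang}. Positivity is proved in Section~\ref{sec:eq}, by an induction modeled on that of the Lov\'asz local lemma \cite{EL}. The same induction gives Theorem~\ref{thm:exact}. Section~\ref{sec:word} treats word length, and Sections~\ref{sec:measure} and~\ref{sec:generic} prove the theorems.

\subsection*{Order of choosing the constants}
We first fix $\rho$ and the walls, which determine constants $D$ and $\lambda$. We set $K=1000$. Next we choose the scale $L\ge10^5D$ in the definition of good pairs, and last we choose $\ep$. The letters $C,c$ denote positive constants that may change from line to line. From Section~\ref{sec:cut} on they may depend on $L$, and in Section~\ref{sec:eq} they do not depend on $\ep$.

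\section{Preliminaries}

We set up notation that treats mapping classes and foliations together, define the kernel $E$, and state the counting results that we need.

Fix a pseudo-Anosov map $\phi$ whose axis lies in the principal stratum (see \cite[Theorem~1.2]{EMR}), and take $P$ on this axis. Condition \eqref{eq:moments} does not depend on $P$. For $x,y\in\G$ and $F\in\MF$, write
\[
d(x,y)=d_\cT(xP,yP),\qquad |x|=d(o,x),\qquad
\|F\|_x=\operatorname{Ext}_{xP}(F)^{1/2},\qquad\|F\|=\|F\|_o .
\]
We use the inequality $\I(F,G)\le\|F\|_x\|G\|_x$ and Kerckhoff's formula $e^{d(x,y)}=\sup_F\|F\|_x/\|F\|_y$ \cite{Ker80}.

\subsection*{Defects}
Put $\bG=\G\sqcup\MF$ and $d(x,F)=|F|=\infty$. On pairs in $\bG$ with at least one entry in $\G$, define a symmetric function $h$ by $h(x,y)=d(x,y)$ and $h(x,F)=\log\|F\|_x$. It is $1$--Lipschitz in $x$. For $x,x'\in\G$ set
\[
(y|y')_x=\tfrac12\big(h(x,y)+h(x,y')-h(y,y')\big),\qquad
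r_y(x,x')=d(x,x')+h(x',y)-h(x,y).
\]
The \emph{defect} $r_y(x,x')$ is nonnegative and subadditive along paths. Also
\[
r_y(x,x')=2(x|y)_{x'},\qquad (x'|y)_x=d(x,x')-\tfrac12r_y(x,x').
\]

\subsection*{The kernel}
Fix a finite filling set $M$ of curves such that $F\mapsto(\I(\alpha,F))_{\alpha\in M}$ is injective \cite{FLP}. The \emph{components} of $x\in\G$ are the curves of $xM$. A foliation is its own only component. Define $\I(y,y')$ on $\bG$ by summing over components. Then, for $x\in\G$ and $y\in\bG$,
\begin{equation}\label{eq:i}
\I(x,y)\asymp\sum_{F\text{ a component of }y}\|F\|_x\asymp e^{h(x,y)} .
\end{equation}
The first comparison holds by compactness of $\PMF$. For $y\in\G$, the second follows from Kerckhoff's formula and $\|G\|_y\asymp\I(y,G)\le\|G\|_x\sum_{F\in yM}\|F\|_x$.

Until Section~\ref{sec:generic}, $\rho$ is H\"older. Then $\psi(F)=(\I(o,F)/\rho(F))^w$ is a positive H\"older function of the coordinates $\I(\alpha,F)/\I(o,F)$, $\alpha\in M$. Indeed, on the compact polyhedron $\{\I(o,\cdot)=1\}$ these coordinates are piecewise linear and injective, hence bi-Lipschitz. Fix $\alpha_0\in M$ and define
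\[
E(x,F)=\frac{\psi(x^{-1}F)}{\I(x,F)^w}=\rho(x^{-1}F)^{-w},\qquad
E(x,y)=\frac{\psi(x^{-1}y\alpha_0)\,\psi(y^{-1}x\alpha_0)}{\I(x,y)^w}.
\]
This kernel is $\G$--invariant, is symmetric on $\G\times\G$, and satisfies $E\asymp e^{-wh}$. Since Thurston measure is invariant and homogeneous of degree $w$,
\begin{equation}\label{eq:H}
H(\gamma,F):=\frac{d\gamma_*\nu_\rho}{d\nu_\rho}([F])=\frac{E(\gamma,F)}{E(o,F)} .
\end{equation}

\subsection*{Counting}
\begin{theorem}\label{thm:count}
\begin{itemize}
\item[(a)] $\#\{x\in\G:|x|\le R\}\le Ce^{wR}$.
\item[(b)] For every $\delta>0$ there is $\ep_1>0$ such that, for each $C_1$, the following set has $O(e^{(w-1+\delta)R})$ elements: those $x$ with $|x|\le R$ for which a geodesic segment in the $\ep_1$--thin part of $\cT$ joins the $C_1$--balls about $P$ and $xP$.
\item[(c)] There is $D_0$ with the following property. For $n\ge1$, let $\cV_n$ be the set of $v\in\G$ such that no $t\in\G$ has both $t\phi^{-n}P$ and $t\phi^nP$ within $D_0$ of $[P,vP]$. Then $\sum_{v\in\cV_n}e^{-(w-\kappa)|v|}<\infty$ for some $\kappa=\kappa(n)>0$.
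\end{itemize}
\end{theorem}

For (a) see \cite{ABEM} and \cite[Theorem~B]{Yang}. Part (b) is \cite[Theorem~1.7]{EMR} for the principal stratum; see \cite[Section~10]{ACT} for the passage to the thin part of $\cT$. It implies that the action is statistically convex-cocompact. Since $\phi$ is contracting \cite{Min}, part (c) is then \cite[Theorem~C]{Yang}.

\section{Walls}\label{sec:walls}

A wall is a pair of small cones in $\MF$ on which the intersection number is bilinear. We choose the cones so that distant walls are exactly nested, and deduce that cross-ratios of $E$ contract.

Let $q_0$ be the unit-area differential at $P$ directing the axis of $\phi$, with vertical and horizontal foliations $F_+$ and $F_-$. They have no saddle connections, and $\I(F_\pm,G)=0$ only if $G$ is a multiple of $F_\pm$. Also $\|F_\pm\|_{\phi^{\pm n}}=e^{-|\phi^n|}$ for $n\ge0$.

Triangulate $q_0$ by saddle connections. Near $q_0$, the real and imaginary periods are linear train-track coordinates for the vertical and horizontal foliations, and the area is bilinear in them; see \cite[Section~5]{Dum} or \cite[Proposition~3.5]{ER}. Choose a small open ball in each of the two coordinates, and call the product of their closures the \emph{box}. Let $U^\pm\subset\MF$ be the open convex cones over the balls. Then $\I$ is bilinear on $U^+\times U^-$, and
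\begin{equation}\label{eq:box}
\I(F,G)\asymp\|F\|\,\|G\|\qquad(F\in U^+,\ G\in U^-).
\end{equation}
After rescaling by factors comparable to $1/\|F\|$ and $1/\|G\|$, such a pair defines a differential in the box.

\begin{lemma}\label{lem:cell}
The ray of $F_+$ has arbitrarily small open conical neighborhoods $V^+$ with the following property. For some $\ell_0$, every differential in the box with vertical foliation in $\partial V^+$ has a vertical saddle connection of length at most $\ell_0$. The same holds for $F_-$ and horizontal saddle connections.
\end{lemma}

\begin{proof}
The sequence of edges crossed by a vertical separatrix depends only on the real periods. Let $V_k\subset U^+$ consist of the foliations for which each separatrix crosses the interiors of the same first $k$ edges as for $F_+$. This is an open cone containing $F_+$. At a point of $U^+\cap\partial V_k$, some separatrix meets a vertex within its first $k$ crossings, which gives a saddle connection of bounded length. It remains to show that any $F\in\bigcap_k\overline{V_k}$ is a multiple of $F_+$.

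Represent $\alpha_0$ on $q_0$ by finitely many horizontal segments and segments of vertical separatrices. Applying the affine map $\phi^j$ represents $\phi^j\alpha_0$ by the same number of such segments, with shorter horizontal ones. Let $F'\in V_k$, where $k$ is large in terms of $j$. Each vertical segment can be replaced by a leaf segment of $F'$ crossing the same edges. The rest of the curve crosses a number of triangles bounded independently of $j$. Hence $\I(F',\phi^j\alpha_0)\le C\|F'\|$, and so $\I(F,\phi^j\alpha_0)$ is bounded in $j$. Since $e^{-|\phi^j|}\phi^j\alpha_0$ converges to a multiple of $F_+$, we get $\I(F,F_+)=0$.
\end{proof}

Choose an open cone $U'\ni F_+$ with $\I>0$ on $\overline{U'}\times(\MF\setminus U^+)$. Then choose $V^+$ from Lemma~\ref{lem:cell} with $\I>0$ on $\overline{V^+}\times(\MF\setminus U')$. In particular $\overline{V^+}\subset U'\subset U^+$, and by compactness \eqref{eq:box} holds on both products. Choose $V^-\subset U^-$ in the same way.

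Each $x\in\G$ is the \emph{center} of two \emph{walls}. One has $U_b^\pm=xU^\pm$ and $V_b^\pm=xV^\pm$, and its \emph{reverse} has the signs exchanged. In distances and norms, a wall stands for its center. We say that $y\in\bG$ lies in a cone if all its components do. For $x\in\G$ and $y\in\bG$, put
\[
B(x,y)=\{b: x\in V_b^-,\ y\in V_b^+\},\qquad
\Theta(x,y)=\{d(x,b):b\in B(x,y)\}.
\]
We call $d(x,b)$ the \emph{time} of $b\in B(x,y)$. For $y\in\G$, reversal identifies $B(x,y)$ with $B(y,x)$.

\begin{proposition}\label{prop:walls}
There is $D\ge1$ such that the following hold for $x\in\G$ and $y\in\bG$.
\begin{itemize}
\item[(a)] Suppose that $x\in U_b^-$ and $y\in U_b^+$, or that one of $x,y$ lies in $V_b^\pm$ and the other does not lie in $U_b^\pm$. Then $r_y(x,b)\le D$.
\item[(b)] Let $a,b\in B(x,y)$ and $t=d(x,b)-d(x,a)\ge0$. Then $d(a,b)\le t+D$. If $t\ge D$, then
\begin{equation}\label{eq:nest}
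U_b^+\subset V_a^+\qquad\text{and}\qquad U_a^-\subset V_b^-.
\end{equation}
\item[(c)] Let $y'\in\bG$, with $y$ or $y'$ in $\G$. If $b\in B(x,y)$ and $d(x,b)<(y|y')_x-D$, then $y'\in U_b^+$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) We may assume $b$ is centered at $o$. By \eqref{eq:i} we must show $\I(x,y)\ge c\,\I(o,x)\I(o,y)$. In the first case, sum \eqref{eq:box} over components. In the second, say one point lies in $V^+$ and the other, $z$, does not lie in $U^+$. Let $G$ be a component of $z$ of largest norm. If $G\notin U'$, the choice of $V^+$ gives the bound. Otherwise $z\in\G$ has another component $G'\notin U^+$, and $C\ge\I(G,G')\ge c\|G\|\|G'\|$. Norms of curves are bounded below, so $|z|$ is bounded, and the bound follows from \eqref{eq:i}.

(b) Let $G$ and $F$ be components of $x$ and $y$. By \eqref{eq:box} at both walls, $\|G\|_b/\|G\|_a\asymp\|F\|_a/\|F\|_b$. Summing over $G$ and using \eqref{eq:i} shows that these ratios are comparable to $e^t$. So the geodesic with foliations $F,G$ passes boundedly close to $aP$ and $bP$ at times differing by $t+O(1)$. This bounds $d(a,b)$.

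Suppose $F'\in U_b^+\cap\partial V_a^+$. Then $(F',G)$ rescales to a differential in the box at $a$ and to one in the box at $b$. The first has a saddle connection along $F'$ of length at most $\ell_0$. Its length is its $G$--measure, so on the second it has length at most $C\ell_0e^{-t}$. The box is a compact subset of the stratum, so this is impossible for large $t$. Thus the connected set $U_b^+$ misses $\partial V_a^+$. It meets $V_a^+$ at $F$, so it lies in $V_a^+$. The other inclusion is symmetric.

(c) Otherwise (a) gives $h(y,y')\ge h(b,y)+h(b,y')-D$, and hence $2(y|y')_x\le2d(x,b)+D$.
\end{proof}

\begin{proposition}\label{prop:cross}
There is $0<\lambda<1$ with the following property. Let $b_0,\dots,b_k$ be walls such that \eqref{eq:nest} holds for each pair $(a,b)=(b_j,b_{j+1})$. If $x,x'\in\G$ lie in $U^-_{b_0}$ and $y,y'\in\bG$ lie in $U^+_{b_k}$, then
\[
\Big|\log\frac{E(x,y)E(x',y')}{E(x,y')E(x',y)}\Big|\le C\lambda^k .
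\]
\end{proposition}

\begin{proof}
Fix $F,F'\in U^+_{b_k}$ and put $\chi=\I(F,\cdot)/\I(F',\cdot)$. By \eqref{eq:box}, the values of $\chi$ on $U^-_{b_k}$ are mutually comparable. Let $m_j$ be the infimum of $\chi$ on $U^-_{b_j}$. Since $F,F'\in U^+_{b_j}$, the function $\I(F,\cdot)-m_j\I(F',\cdot)$ is linear and nonnegative on the open cone $U^-_{b_j}$. Its values at unit vectors of the smaller cone $V^-_{b_j}$ are therefore uniformly comparable. Thus $\sup(\chi-m_j)\le C\inf(\chi-m_j)$ on $V^-_{b_j}$, which contains $U^-_{b_{j-1}}$. So the oscillation of $\chi$ shrinks by a factor $\lambda_0=1-1/C$ at each wall, and
\[
\I(F,G)\,\I(F',G')=e^{O(\lambda_0^k)}\,\I(F,G')\,\I(F',G)
\qquad(G,G'\in U^-_{b_0}).
\]
Summing over components gives the estimate with $\I$ in place of $E$. Summing only over $G'\in xM$ shows that the coordinates of $[x^{-1}F]$ and $[x^{-1}F']$ differ by $O(\lambda_0^k)$. Hence $\psi(x^{-1}F)/\psi(x^{-1}F')=e^{O(\lambda^k)}$ for some $\lambda_0\le\lambda<1$. The same holds for $x'$. For $y$ or $y'$ in $\G$ it holds with the roles of the two sides exchanged. These ratios account for all the factors $\psi$.
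\end{proof}

\begin{lemma}\label{lem:barrier}
Given $C_1$, the following holds for all large $n$. Let $t\in\G$, $y\in\bG$, and $\{p,p'\}=\{t\phi^{-n},t\phi^n\}$. If
\[
|p|+d(p,p')+h(p',y)\le h(o,y)+C_1,
\]
then $B(o,y)$ contains a wall centered at $t$.
\end{lemma}

\begin{proof}
Say $p'=t\phi^n$, and put $\ell=|\phi^n|$. The hypothesis gives $h(t,y)\ge\ell+h(p',y)-C_1$. Hence
\[
\I(y,tF_+)\le Ce^{h(p',y)}\|tF_+\|_{p'}\le Ce^{C_1-2\ell}e^{h(t,y)} .
\]
So the largest component of $t^{-1}y$ tends projectively to $F_+$ as $n\to\infty$, uniformly in $t$ and $y$. If $y\in\G$, this component has norm at least $ce^{\ell-C_1}$ and bounded intersection with the other components, so they also tend to $F_+$. Thus $y\in tV^+$ for large $n$. Likewise $o\in tV^-$.
\end{proof}

\section{Good pairs}\label{sec:good}

A pair is good if each stretch without walls is short compared with its distance from the endpoints. We show that this property survives the concatenation of nearly aligned steps, with no loss in the constants.

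\begin{definition}
For $t\ge0$, the \emph{window} at $t$ is $J(t)=[t,\,t+(t+L)/100]$. A pair $(x,y)\in\G\times\bG$ \emph{starts well} if every window contained in $[0,d(x,y))$ meets $\Theta(x,y)$. It is \emph{good} if it starts well and, in case $y\in\G$, so does $(y,x)$.
\end{definition}

Pairs at distance at most $L/100$ are good.

\begin{lemma}\label{lem:keep}
Suppose $(x,y)$ starts well, $b\in B(x,y)$, and $y'\in\bG$, with $y$ or $y'$ in $\G$.
\begin{itemize}
\item[(a)] If $1.02\,(d(x,b)+L)\le(y|y')_x$, then $y'\in V_b^+$.
\item[(b)] If $d(x,b)\ge1.1\,(y|y')_x+L$, then $y'\in V_b^-$.
\end{itemize}
Part (b) uses only the windows that end before $d(x,b)-D$.
\end{lemma}

\begin{proof}
(a) Take $b'\in B(x,y)$ with time in $J(d(x,b)+D)$. Proposition~\ref{prop:walls}(c),(b) give $y'\in U_{b'}^+\subset V_b^+$.

(b) The window $J((y|y')_x+2D)$ ends before $d(x,b)-D\le d(x,y)$. Take $b'\in B(x,y)$ with time in it. If $y'\notin U^-_{b'}$, then $r_y(x,b')\le D$ and $r_{y'}(x,b')\le D$. This gives $(y|y')_x\ge d(x,b')-D$, a contradiction. So $y'\in U_{b'}^-\subset V_b^-$.
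\end{proof}

\begin{lemma}\label{lem:halves}
Let $x,y\in\G$ and $\ell=d(x,y)\ge100L$. Suppose that $(x,y')$ and $(y,x')$ start well, where $r_{y'}(x,y)\le\ell/10$ and $r_{x'}(y,x)\le\ell/10$. Then $(x,y)$ is good.
\end{lemma}

\begin{proof}
We have $(y|y')_x\ge0.95\,\ell$. By Lemma~\ref{lem:keep}(a), $J(t)$ meets $\Theta(x,y)$ for $t\le2\ell/3$. In the same way it meets $\Theta(y,x)$. Now let $J(t)=[t,t']\subset[0,\ell)$ with $t>2\ell/3$, and put $s=\ell-t'+D\le\ell/3$. Take a wall of $B(y,x)$ with time $s'\in J(s)$. Its distance from $x$ lies in $[\ell-s',\ell-s'+D]$. This interval is contained in $J(t)$, since $\ell-s'\ge t+(t-s)/100-D\ge t$. The same argument applies to $(y,x)$.
\end{proof}

Given $y\in\bG$ and a path $\omega=(x_0,\dots,x_n)$ in $\G$ with $n\ge1$, write
\[
d_i=d(x_i,x_{i+1}),\quad r_i=r_y(x_i,x_{i+1}),\quad
\tau_m=\sum_{i<m}d_i,\quad R_m=\sum_{i<m}(r_i+L).
\]
The \emph{cost} of $\omega$ is $R=R_n$.

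\begin{proposition}[Splicing]\label{prop:splice}
Put $x_{n+1}=y$. Suppose $(x_i,x_{i+1})$ is good for $0\le i\le n$, and $\tau_m\ge KR_m$ for $1\le m\le n$. Then $(x_0,y)$ starts well.
\end{proposition}

\begin{proof}
Put $u_i=h(x_0,y)-h(x_i,y)=\tau_i-\sum_{j<i}r_j$ for $i\le n$, and $u_{n+1}=d(x_0,y)$. Then $u_i\ge L$ for $i\ge1$. Put $s_0=0$ and
\[
s_i=L+2\min\{(x_0|x_{i+1})_{x_i},\,(x_0|y)_{x_i}\}\qquad(1\le i\le n).
\]
The sum $\sum_{0<i<m}2(x_0|x_{i+1})_{x_i}+2(x_0|y)_{x_m}$ telescopes to $\sum_{j<m}r_j$. Hence $\sum_{i\le m}s_i\le R_m$. Define the possibly empty intervals
\[
Z_i=[u_i+s_i,\,u_{i+1}-L]\quad(i<n),\qquad Z_n=[u_n+s_n,\,u_{n+1}).
\]

We claim that if $b\in B(x_i,x_{i+1})$ and $u_i+d(x_i,b)\in Z_i$, then
\begin{equation}\label{eq:splice}
b\in B(x_0,y),\qquad |d(x_0,b)-u_i-d(x_i,b)|\le D .
\end{equation}
For $i<n$ we have $d(b,x_{i+1})\ge r_i+L$. So Lemma~\ref{lem:keep}(b), applied to $(x_{i+1},x_i)$, gives $y\in V_b^+$. The same is true for all earlier walls of this step. For $i\ge1$ we may therefore apply Lemma~\ref{lem:keep}(b) to either of the pairs $(x_i,x_{i+1})$ and $(x_i,y)$. Since $d(x_i,b)\ge s_i$, we get $x_0\in V_b^-$. The estimate in \eqref{eq:splice} follows from $r_y(x_0,b),r_y(x_i,b)\in[0,D]$.

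Suppose that $J=J(t)\subset[0,u_{n+1})$ misses $\Theta(x_0,y)$. Then $J\not\subset Z_0$ by the claim. Also $J\not\subset Z_i$ for $i\ge1$. Indeed, $u_i+J(t-u_i+D)$ lies in $J$ at distance at least $D$ from its ends, because $u_i\ge L$, and \eqref{eq:splice} would give a wall with time in $J$.

So each nonempty $J\cap Z_i$ contains the left endpoint of $Z_i$, with $i\ge1$, or the right endpoint, with $i<n$. In the first case its length is at most $s_i$; otherwise apply \eqref{eq:splice} to a wall of $B(x_i,x_{i+1})$ with time in $J(s_i+D)$. In the second case its length is at most $r_i+L$; otherwise apply \eqref{eq:splice} to a wall whose distance from $x_{i+1}$ lies in $J(r_i+L+2D)$. It follows that $J$ is covered by the intervals
\[
Y_i=[u_i-r_{i-1}-2L,\ u_i+2s_i],\qquad1\le i\le n .
\]
Let $m$ be the largest index with $Y_m\cap J\ne\emptyset$. Then $(K-3)R_m\le\tau_m-3R_m\le1.01(t+L)$. Therefore
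\[
|J|\le\sum_{i\le m}|Y_i|\le4R_m<(t+L)/100,
\]
a contradiction.
\end{proof}

Call $\omega$ a \emph{return path for $y$} if all its steps $(x_i,x_{i+1})$ are good, $(x_n,y)$ is good, and $(x_i,y)$ is not good for $0<i<n$. After its first step, such a path can travel only a distance proportional to its cost.

\begin{lemma}\label{lem:return}
Let $\omega$ be a return path for $y$. If $(x_0,y)$ is good or $y\in\MF$, then $\sum_{0<i<n}d_i\le2KR$.
\end{lemma}

\begin{proof}
Suppose not. As in Pliss's lemma, choose $1\le m\le n$ maximizing $A_m=\sum_{m\le i<n}(d_i-K(r_i+L))$. Then $A_m\ge A_1>KR$, so $m<n$. By maximality, Proposition~\ref{prop:splice} applies to $(x_m,\dots,x_n)$, and $(x_m,y)$ starts well. If $y\in\G$, then $d(x_m,y)\ge A_m>KR$ and $r_{x_0}(y,x_m)=r_y(x_0,x_m)\le R$. So Lemma~\ref{lem:halves} applies with $y'=y$ and $x'=x_0$. In both cases $(x_m,y)$ is good, a contradiction.
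\end{proof}

\section{Frequency of cut points}\label{sec:cut}

We show that most pairs can be divided in many places into two pairs that start well. Each such place will remove a fixed fraction of the remainder in Section~\ref{sec:eq}.

Call $x\in\G$ a \emph{cut point} for $y\in\bG$ if $r_y(o,x)\le D$, both $(x,o)$ and $(x,y)$ start well, and $|x|,d(x,y)\ge100L$. If moreover $(o,y)$ is good, then $(o,x)$ and $(x,y)$ are good by Lemma~\ref{lem:halves}. Let $N(y)\le\infty$ be the number of distinct values of $|x|$ over the cut points for $y$.

\begin{proposition}\label{prop:cut}
For all large $L$, there is $\cE\subset\G$ with $\sum_{x\in\cE}e^{-(w-c)|x|}<\infty$ such that $N(y)\ge c|y|-C$ for $y\in\G\setminus\cE$. Also $N(F)=\infty$ for almost every $F$. Finally, $\nu_\rho\{[F]:(o,F)\text{ is good}\}\to1$ as $L\to\infty$.
\end{proposition}

\begin{proof}
\emph{Almost every $\Theta(o,F)$ is unbounded.} By ergodicity \cite{Mas,Vee}, almost every $[F]$ is the vertical foliation of a Teichm\"uller ray that is dense in the principal stratum modulo $\G$. Along this ray the logarithm of the norm of $F$ decreases at unit speed. For each $n$, the ray passes within distance $1$ of $t\phi^{-n}P$ and then of $t\phi^nP$, for infinitely many $t$. Lemma~\ref{lem:barrier} applies, with $C_1$ depending only on the initial point of the ray. We consider only such $F$ below.

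\emph{Gaps.} The points of $\Theta(o,y)$ divide $(0,|y|)$ into open intervals, called gaps. To each dividing point attach the center of a wall with that time. Attach $o$ to $0$, and $y$ to $|y|$ if $y\in\G$. We claim that there is a fixed $n$ such that $a^{-1}b\in\cV_n$ whenever $a,b$ are attached to the ends of a gap. By Proposition~\ref{prop:walls},
\[
d(a,b)\le|b|-|a|+D,\qquad |a|+d(a,b)+h(b,y)\le h(o,y)+2D .
\]
If $a^{-1}b\notin\cV_n$, then $[aP,bP]$ passes within $D_0$ of both points $t\phi^{\pm n}P$ for some $t$. Lemma~\ref{lem:barrier}, with $C_1=2D+4D_0$, gives a wall of $B(o,y)$ centered at $t$. Its time lies between $|a|+|\phi^n|-C_1$ and $|b|-|\phi^n|+C_1$, hence in the gap if $n$ is large. This proves the claim. Fix this $n$ and $\kappa=\kappa(n)$.

\emph{Long gaps are rare.} Put $\theta=10^{-5}$ and $\beta=\kappa\theta/2$. Given $L_0$, let $\cE$ be the set of $x$ that can be written as $u_0v_1u_1\cdots v_ku_k$ with $v_i\in\cV_n$ and
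\[
|v_i|\ge L_0,\qquad \sum|v_i|\ge\theta|x|,\qquad
\sum|u_i|+\sum|v_i|\le|x|+(2k+1)D .
\]
For such $x$,
\[
e^{-(w-\beta)|x|}\le e^{(w+\beta)(2k+1)D}\prod_ie^{-(w+\beta)|u_i|}\prod_ie^{-(w-\kappa)|v_i|}.
\]
By Theorem~\ref{thm:count}(a),(c), the sum over each $u_i$ is finite, and the sum over each $v_i$ tends to $0$ as $L_0\to\infty$. Fix $L_0$ so large that the resulting geometric series in $k$ converges. Then $\sum_\cE e^{-(w-\beta)|x|}<\infty$.

Call a gap long if its length is at least $L_0$. If $x\notin\cE$ is attached to a time $u>0$, then the long gaps in $[0,u]$ have total length less than $\theta u$. If $b\in B(o,F)$, then $H(b,F)\ge ce^{w|b|}$. Since $H(b,\cdot)$ has integral one, the set of such $[F]$ has measure at most $Ce^{-w|b|}$. By Borel--Cantelli, for almost every $F$ only finitely many walls of $B(o,F)$ are centered in $\cE$. For such $F$, every gap $(u',u)$ has length at most $\theta u+C(F)$. So $(o,F)$ is good for all large $L$, which proves the last assertion.

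\emph{Clear times.} Take $L\ge1000L_0$. Call $u\in\Theta(o,y)\cap[100L,|y|-100L]$ \emph{clear} if its distance from each long gap $I$ is at least $1000|I|$. Apart from bounded intervals at the ends, each point of $(0,|y|)$ outside the $1001|I|$--neighborhoods of the long gaps is within $L_0$ of a clear time. For $y\in\G\setminus\cE$ these neighborhoods have total length at most $2003\,\theta|y|$, so there are at least $c|y|-C$ clear times. For almost every $F$ and all large $R$, the neighborhoods that meet $[0,R]$ come from gaps in $[0,2R]$ and have total length at most $R/10$. So there are infinitely many clear times.

It remains to show that the center $x$ of a wall with clear time $u$ is a cut point. For $t\ge0$, each of the two intervals
\begin{equation}\label{eq:clear}
u\pm[t,\,t+(t+L)/900]
\end{equation}
meets $\Theta(o,y)$, provided it lies in $(0,|y|)$. So $B(o,y)$ has walls $b^\pm$ with times in $u\pm[2D,L/500]$. We have $x\in U^+_{b^-}$ by Proposition~\ref{prop:walls}(c). We have $x\in U^-_{b^+}$ by part (a) of that proposition, since $|x|<|b^+|-D$. By part (b), a wall $b\in B(o,y)$ lies in $B(x,y)$ if $|b|\ge u+L/400$, and in $B(o,x)$ if $|b|\le u-L/400$. In both cases $d(x,b)$ is within $D$ of $\big||b|-u\big|$. Applying \eqref{eq:clear} with $t+L/400$ in place of $t$ gives the wall required in $J(t)$, for both $(x,y)$ and $(x,o)$.
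\end{proof}

From now on $L$ is large enough for Proposition~\ref{prop:cut}, and so large that the ball $\{|x|\le L/100\}$ generates $\G$.

\section{A positive solution of the first-return equation}\label{sec:eq}

We now find the weights of the walk. The argument covers two cases at once. In each we specify a set $\Sigma\subset\G$ of steps, a set of \emph{targets} containing $\Sigma$, and for each target $y$ a set $\Omega_y$ of paths starting at $o$.

\smallskip
\noindent\emph{Case A (Theorem~\ref{thm:exact}).} Here $\Sigma=\{\gamma:(\gamma,o)\text{ starts well}\}$. Every $y\in\bG$ is a target, and $\Omega_y$ consists of the one-step paths $(o,\gamma)$, $\gamma\in\Sigma$.

\smallskip
\noindent\emph{Case B (Theorem~\ref{thm:sym}).} The targets are the $y\in\bG$ with $(o,y)$ good, and $\Sigma$ is the set of targets in $\G$. The set $\Omega_y$ consists of the return paths for $y$ starting at $o$.

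\smallskip
Given $f\colon\Sigma\to[0,1]$, put $\mu(\gamma)=\ep f(\gamma)E(o,\gamma)$ on $\Sigma$ and $\mu=0$ elsewhere. For $\omega=(o,x_1,\dots,x_n)$ set
\[
\mu(\omega)=\prod_{i<n}\mu(x_i^{-1}x_{i+1}),\qquad
p_y(\omega)=\mu(\omega)\frac{E(x_n,y)}{E(o,y)} .
\]
The equation to be solved is
\begin{equation}\label{eq:main}
f(y)=1-\sum_{\omega\in\Omega_y}p_y(\omega)\qquad(y\in\Sigma).
\end{equation}
For the other targets we take \eqref{eq:main} as the definition of $f(y)$.

\begin{proposition}\label{prop:solve}
For all small $\ep$, equation \eqref{eq:main} has a solution $f\colon\Sigma\to(0,1]$ such that $0\le f(y)\le(1-c\ep)^{N(y)}$ for every target $y$.
\end{proposition}

\subsection*{Locating a path along the walls}
For $y\in\bG$ put $b_0=o$, and let $b_{j+1}$ be a wall of $B(o,y)$ whose time is smallest among those at least $|b_j|+D$. Let $m(y)\le\infty$ be the last index. It is finite for $y\in\G$. Every wall of $B(o,y)$ is within $2D$ of some $b_j$.

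Let $\gamma\in\Sigma$ and $r=r_y(o,\gamma)$. Either $|\gamma|\le0.6r+2L$, or $B(\gamma,o)$ has a wall with time in $J(0.55r+L)$. By Lemma~\ref{lem:keep}(b), the reverse of that wall is in $B(o,y)$. So we can choose an index $j(\gamma)$ with
\begin{equation}\label{eq:attach}
d(\gamma,b_{j(\gamma)})\le0.6\,r_y(o,\gamma)+3L .
\end{equation}
By Theorem~\ref{thm:count}(a), at most $Ce^{0.6ws}$ elements of $\Sigma$ have a given index and defect at most $s$. Since $0.6w<w-0.6$, we obtain, uniformly in $y$ and $j$,
\begin{equation}\label{eq:sum1}
\sum_{\gamma\in\Sigma,\ j(\gamma)=j}e^{-(w-0.6)r_y(o,\gamma)}\le C .
\end{equation}
As $|\gamma|\ge j(\gamma)-0.6r-3L$, summing over $j$ and translating gives
\begin{equation}\label{eq:sum2}
\sum_{x'\in x\Sigma}e^{-(w-\frac12)r_y(x,x')-d(x,x')/(8K)}\le C\qquad(x\in\G,\ y\in\bG).
\end{equation}

For $\omega\in\Omega_y$ with first step $x_1$ and cost $R$, put
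\[
j^-(\omega)=j(x_1)-\lceil20KR\rceil,\qquad
j^+(\omega)=\min\{j(x_1)+\lceil20KR\rceil,\ m(y)\}.
\]
Since $E\asymp e^{-wh}$, telescoping gives a constant $C_0$ with
\[
p_y(\omega)\le f(x_1)\,q_y(\omega),\qquad q_y(\omega):=\prod_{i<n}C_0\,\ep\,e^{-wr_i}.
\]

\begin{lemma}\label{lem:q}
For small $\ep$, every target $y$ and every $k$,
\[
\sum_{\omega\in\Omega_y,\ j^+(\omega)=k}q_y(\omega)\,e^{R/8}\le C\ep .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:return}, or trivially in Case A, $\sum_{0<i<n}d_i/(8K)\le R/4$. Hence
\begin{equation}\label{eq:product}
q_y(\omega)e^{R/4}\le C\ep\,e^{-(w-\frac12)r_0}\prod_{0<i<n}C\ep\,e^{-(w-\frac12)r_i-d_i/(8K)} .
\end{equation}
Sum over $x_n,\dots,x_2$ by \eqref{eq:sum2}, and then over $x_1$ with $j(x_1)=j$ by \eqref{eq:sum1}. The total is at most $\sum_{n\ge1}(C\ep)^n\le2C\ep$. If $j^+(\omega)=k$, then $0\le k-j\le21KR$. So the spare factor $e^{-R/8}$ makes the sum over $j$ converge.
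\end{proof}

\subsection*{Changing the target}
The next lemma says that paths located well before $\omega$ do not distinguish the target of $\omega$ from its first step.

\begin{lemma}\label{lem:compare}
Let $z$ be a target, let $\omega\in\Omega_z$ have first step $\gamma$ and cost $R$, and let $(y,y')$ be $(z,\gamma)$ or $(\gamma,z)$. Use the walls and indices of $y$. Suppose $1\le a\le m(y)$ and $|b_a|\le|\gamma|-10KR$. If $\omega'\in\Omega_y$ has $k=j^+(\omega')<a$, then $\omega'\in\Omega_{y'}$, its first step is shorter than $\gamma$, and
\[
p_{y'}(\omega')\ge(1-C\lambda^{a-k})\,p_y(\omega').
\]
\end{lemma}

\begin{proof}
Let $R'$ be the cost of $\omega'$ for $y$, and let $x$ be one of its vertices after the initial one. Since $k<m(y)$, we get $|x|\le|b_k|-10KR'$ from \eqref{eq:attach} and Lemma~\ref{lem:return}. Thus $|x|<|\gamma|$, and $x\in U^-_{b_k}$ by Proposition~\ref{prop:walls}(a). Since $(\gamma|z)_o\ge|\gamma|-R/2$, Proposition~\ref{prop:walls}(c) puts both $\gamma$ and $z$ in $U^+_{b_a}$. The ratio $p_{y'}(\omega')/p_y(\omega')$ is a cross-ratio of $E$, so the inequality follows from Proposition~\ref{prop:cross}. This finishes Case A.

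In Case B it remains to show that $(x,\gamma)$ is good if and only if $(x,z)$ is. Proposition~\ref{prop:walls}(a) at $b_a$ gives
\[
|h(x,\gamma)-h(o,\gamma)-h(x,z)+h(o,z)|\le2D .
\]
Hence $r_\gamma(o,x)\le R'$, $r_z(o,x)\le R'$, and $r_z(x,\gamma)\le r_z(o,\gamma)+2D\le R$. Also $d(x,\gamma)\ge10K(R+R')$.

If $(x,z)$ is good, apply Lemma~\ref{lem:halves} to $(x,\gamma)$, using that $(x,z)$ and $(\gamma,o)$ start well. Conversely, suppose $(x,\gamma)$ is good, and replace the initial vertex of $\omega$ by $x$. The new path has cost at most $2R$, so $(x,z)$ starts well by Proposition~\ref{prop:splice}. If $z\in\G$, then $d(x,z)\ge d(x,\gamma)-R\ge10KR'$ and $(z,o)$ starts well. So Lemma~\ref{lem:halves} shows that $(x,z)$ is good.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:solve}]
Consider the self-map of $[0,1]^\Sigma$ that sends $f$ to the positive part of the right side of \eqref{eq:main}. For $y\in\Sigma$ we have $\sum_{\Omega_y}q_y<\infty$ by Lemma~\ref{lem:q}, so this map is continuous in the product topology. Let $f$ be a fixed point, given by the Schauder--Tychonoff theorem. For a target $y$ define the partial remainders
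\[
f_k(y)=1-\sum_{\omega\in\Omega_y,\ j^+(\omega)\le k}p_y(\omega),
\]
so that $f_k(y)=1$ for $k<0$. Fix $0<\sigma\le1/(400K)$ with $\lambda e^\sigma<1$.

\emph{Positivity.} We prove by induction on $k\le m(y)$ that
\begin{equation}\label{eq:slow}
f_k(y)\ge e^{-\sigma}f_{k-1}(y)>0 .
\end{equation}
First observe that, in the setting of Lemma~\ref{lem:compare}, if \eqref{eq:slow} holds for $y$ and all $k<a$, then
\begin{equation}\label{eq:transfer}
1-\sum_{\omega'\in\Omega_y,\ j^+(\omega')<a}p_{y'}(\omega')
\le f_{a-1}(y)+C\sum_{0\le k<a}\lambda^{a-k}f_{k-1}(y)\le Cf_{a-1}(y).
\end{equation}
This is trivially true for $a\le0$ as well.

Assume \eqref{eq:slow} below $k$. Let $\omega\in\Omega_y$ have $j^+(\omega)=k$, first step $\gamma$ and cost $R$, and put $a=j^-(\omega)$. If $a\ge1$, then $|b_a|\le|\gamma|-10KR$ by \eqref{eq:attach}. Apply \eqref{eq:transfer} with $y'=\gamma$. The paths in that sum belong to $\Omega_\gamma$, and $0\le k-a\le42KR$. So the fixed point equation gives
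\[
f(\gamma)\le Cf_{a-1}(y)\le Ce^{\sigma(k-a)}f_{k-1}(y)\le Ce^{R/8}f_{k-1}(y).
\]
By Lemma~\ref{lem:q}, $f_{k-1}(y)-f_k(y)\le C\ep f_{k-1}(y)$. This proves \eqref{eq:slow} for small $\ep$. Hence the right side of \eqref{eq:main} is nonnegative for every target, and positive when $m(y)<\infty$. In particular $f$ solves \eqref{eq:main} and is positive on $\Sigma$.

\emph{Decay.} Fix a target $z$. Let $A(t)$ be $1$ minus the sum of $p_z(\omega)$ over those $\omega\in\Omega_z$ whose first step has length less than $t$. This function is nonincreasing, and $f(z)\le A\le1$. Let $x$ be a cut point for $z$. Then $\omega=(o,x)$ belongs to $\Omega_z$, has cost at most $2L$, and satisfies $p_z(\omega)\ge c\ep f(x)$. Apply Lemma~\ref{lem:compare} and \eqref{eq:transfer} with $(y,y')=(x,z)$ and $a=m(x)-\lceil40KL\rceil$. Together with \eqref{eq:slow}, they give
\[
A(|x|)\le Cf_{a-1}(x)\le Cf_{m(x)}(x)=Cf(x).
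\]
So $A(t)\le A(|x|)-p_z(\omega)\le(1-c\ep)A(|x|)$ for $t>|x|$. Iterating over the cut points gives $f(z)\le(1-c\ep)^{N(z)}$.
\end{proof}

\section{Word length}\label{sec:word}

A thin excursion of length $T$ can have word length about $e^T$, and by Theorem~\ref{thm:count}(b) it has frequency at most about $e^{-T}$. These exponents balance, so an arbitrarily small exponential moment is enough to reach every $p<1$.

\begin{proposition}\label{prop:word}
If $\mu(\gamma)\le Ce^{-w|\gamma|}$ and $\sum\mu(\gamma)e^{a|\gamma|}<\infty$ for some $a>0$, then $\sum\mu(\gamma)\word\gamma^{\,p}<\infty$ for all $0<p<1$.
\end{proposition}

\begin{proof}
We first note that
\begin{equation}\label{eq:word}
\word v\le C(1+|v|)e^{|v|}.
\end{equation}
By the Masur--Minsky formula \cite[Theorem~6.12]{MM}, $\word v$ is coarsely the sum of the large subsurface projections between a fixed marking and its image under $v$. By Rafi's formula \cite[Theorem~1.1]{Raf}, $|v|$ is coarsely the same sum with each annular term replaced by its logarithm. So the nonannular terms contribute $O(1+|v|)$, and there are $O(1+|v|)$ annular terms. Each annular term is at most linear in the intersection number of the two markings, which is $O(e^{|v|})$. This gives \eqref{eq:word}.

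Fix $\delta>0$ and take $\ep_1$ from Theorem~\ref{thm:count}(b), small enough that $P$ is thick. The thick part lies in a bounded neighborhood of $\G P$. Each maximal thin subsegment of $[P,xP]$ of length at least $1$ gives a factorization $x=uvu'$, where $v$ is counted in Theorem~\ref{thm:count}(b) and $|u|+|v|+|u'|\le|x|+C$. The rest of $[P,xP]$ stays near $\G P$. So $\word x\le C(1+|x|)+C\sum\word v$, where the sum is over these factorizations. For a given $v$, at most $C(1+R)e^{w(R-|v|)}$ pairs $(u,u')$ occur with $|x|\le R$. By \eqref{eq:word} and Theorem~\ref{thm:count}(b),
\[
\sum_{|x|\le R}\word x\le C(1+R)^3e^{(w+\delta)R}\le Ce^{(w+2\delta)R}.
\]
H\"older's inequality now gives
\[
\sum_{R-1<|x|\le R}\mu(x)\word x^{\,p}\le C\,e^{-a(1-p)R}\,e^{2\delta pR}.
\]
This is summable over integers $R$ once $2\delta p<a(1-p)$.
\end{proof}

If $\mu*\nu_\rho=\nu_\rho$, then $\mu(\gamma)\max H(\gamma,\cdot)\le1$, so the first hypothesis is automatic. Thus Proposition~\ref{prop:word} also applies to the walks of \cite{ER}.

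\section{Construction of the measures}\label{sec:measure}

We now deduce the main theorems from Proposition~\ref{prop:solve}. In either case, let $\mu$ be the measure given by the solution $f$. By Propositions~\ref{prop:cut} and~\ref{prop:solve}, $f(\gamma)$ decays exponentially in $|\gamma|$ outside $\cE$. Since $\mu(\gamma)\le Cf(\gamma)e^{-w|\gamma|}$, the bound on $\cE$ and Theorem~\ref{thm:count}(a) give an exponential moment. Proposition~\ref{prop:word} then gives \eqref{eq:moments}. Moreover, $f(F)=0$ for almost every target $F\in\MF$.

Full support can be arranged afterwards. The support $\Sigma$ of $\mu$ contains a symmetric generating set. Once $\mu$ is known to be a probability measure, replace it by $(1-t)\sum_{k\ge1}t^{k-1}\mu^{*k}$, where $t>0$ and $t\sum\mu(\gamma)e^{a|\gamma|}<1$. This preserves stationarity and symmetry. It preserves \eqref{eq:moments} because $|\cdot|$ and $\word\cdot^{\,p}$ are subadditive.

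\begin{proof}[Proof of Theorem~\ref{thm:exact}]
In Case A, by \eqref{eq:H}, the equality $f(F)=0$ reads $\sum_\gamma\mu(\gamma)H(\gamma,F)=1$. Hence $\mu*\nu_\rho=\nu_\rho$. Comparing masses shows that $\mu$ is a probability measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
We may assume $\delta<1$. Use Case B, with $L$ so large that $\Lambda=\{[F]:(o,F)\text{ is good}\}$ has $\nu_\rho$--measure greater than $1-\delta$.

\emph{The stationary measure.} For any $F\in\MF$, let $Q(F)$ be the sum of $p_F(\omega)$ over the return paths for $F$ starting at $o$. Put $\zeta=1$ on $\Lambda$ and $\zeta=Q$ elsewhere. Since $Q=1-f$ on $\Lambda$, we have $Q=\zeta$ almost everywhere.

Suppose $[F]\notin\Lambda$. Repeating the initial vertex of a return path gives another return path, of cost $R+L$. So Lemma~\ref{lem:return} bounds the entire length of the original path by $2K(R+L)$. As in \eqref{eq:product}, we can then sum over every vertex by \eqref{eq:sum2}, and we get $Q(F)\le C\ep$. Thus $\mathbf 1_\Lambda\le\zeta\le1$ for small $\ep$.

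A return path with first step $\gamma$ stops there if $(\gamma,F)$ is good. Otherwise it continues with a return path from $\gamma$. Hence
\[
Q(F)=\sum_\gamma\mu(\gamma)H(\gamma,F)\,\zeta(\gamma^{-1}F),
\]
and so $\mu*(\zeta\nu_\rho)=\zeta\nu_\rho$. This measure is finite and nonzero, so $\mu$ is a probability measure. The set $\{\zeta>0\}$ is invariant modulo null sets under the generating set $\Sigma=\Sigma^{-1}$. By ergodicity of $\G$ on $\PMF$ \cite{Mas}, it has full measure. Normalizing $\zeta\nu_\rho$ gives the required $\nu$.

\emph{The Green function.} Put $E_0(\gamma)=\ep E(o,\gamma)\mathbf 1_\Sigma(\gamma)$. This function is symmetric, and it dominates both $\mu$ and the reflected measure $\check\mu$. By \eqref{eq:sum2} with $y=o$,
\[
\sum_{x'}E_0(x^{-1}x')\,e^{-(w-\frac12)(|x'|-|x|)}
\le C\ep\sum_{x'\in x\Sigma}e^{-(w-\frac12)r_o(x,x')-d(x,x')/2}\le C\ep,
\]
with $C$ independent of $\ep$. By the Schur test, left and right convolution by $E_0$, $\mu$ or $\check\mu$ have norm at most $C\ep$ on $\ell^2(\G)$. Multiplying \eqref{eq:main} by $E_0(y)$ gives
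\[
E_0(y)=\mu(y)+\sum_{\omega\in\Omega_y}\mu(\omega)\,E_0(x_n^{-1}y)\qquad(y\in\Sigma).
\]
Here $x_n^{-1}y\in\Sigma$, so we can iterate. Every path from $o$ to $y$ with good steps splits uniquely into a sequence of return paths for $y$ and one last step. The remainder after $k$ iterations is at most $\sum_{j\ge k}\mu^{*j}*E_0(y)$, which tends to zero for small $\ep$. Therefore $\sum_{k\ge1}\mu^{*k}=E_0$ on $\Sigma$. This is \eqref{eq:green}.

\emph{Symmetry.} Reflecting gives $\sum_{k\ge1}\check\mu^{*k}=E_0$ on $\Sigma$ too. So $\mu-\check\mu$ equals $-\sum_{k\ge2}(\mu^{*k}-\check\mu^{*k})$ on $\Sigma$, and it vanishes elsewhere. Hence
\[
\|\mu-\check\mu\|_2\le\sum_{k\ge2}k\,(C\ep)^{k-1}\|\mu-\check\mu\|_2 .
\]
For small $\ep$ this forces $\mu=\check\mu$.
\end{proof}

\section{Continuous densities}\label{sec:generic}

We finish by showing that a small, rapidly oscillating perturbation of the density is incompatible with any given moment bound.

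\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Fix $\nu_0=\nu_{\rho_0}$ and identify $\rho$ with the positive continuous function $\psi=(\rho_0/\rho)^w$ on $\PMF$, in the uniform topology. Then $\nu_\rho$ is proportional to $\psi\nu_0$. Let $Z$ be the finite kernel of the action on $\PMF$.

The fixed set of any $\gamma\notin Z$ is null. Otherwise the piecewise linear map $\gamma$ is scalar on an open cone, and the scalar is $1$ because the cone contains curves. Then $\gamma$ fixes an open set of filling pairs, hence an open subset of $\cT$, and $\gamma\in Z$.

Let $\mathcal M_k$ be the set of probability measures on $\G\setminus Z$ with $\sum\mu\Phi\le k$. It is compact in $\ell^1(\G)$. So the set $X_k$ of those $\psi$ for which $\psi\nu_0$ is stationary for some $\mu\in\mathcal M_k$ is closed. Conditioning a non-elementary $\mu$ on $\G\setminus Z$ preserves stationarity. It therefore suffices to show that each $X_k$ has empty interior.

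Suppose $\psi$ is an interior point, scaled so that $\nu=\psi\nu_0$ has mass one. Choose $0<\delta<1$ so that $(1+\delta\chi)\psi\in X_k$ for every continuous $\chi$ with $|\chi|\le1$. Choose a finite set $A\subset\G\setminus Z$ with $\mu(A)\ge1-\delta/10$ for all $\mu\in\mathcal M_k$. There is such a $\chi$ with
\[
\int\chi^2\,d\nu\ge0.9,\quad
\Big|\int\chi\circ\gamma\,d\nu\Big|\le\frac\delta{10}\ \ (\gamma\in A\cup\{o\}),\quad
\Big|\int\chi\cdot(\chi\circ\gamma)\,d\nu\Big|\le\frac1{10}\ \ (\gamma\in A).
\]
To find it, assign independent random signs to the cells of a fine partition. For $\gamma\in A$ and almost every $(\xi,\xi')$, the four points $\xi,\gamma\xi,\xi',\gamma\xi'$ are distinct. So the second moments of the last two kinds of integral tend to zero with the mesh. Choose suitable signs and approximate in $L^1(\nu)$ by a continuous function bounded by $1$.

Now integrate $\chi$ against both sides of $(1+\delta\chi)\nu=\mu*((1+\delta\chi)\nu)$, where $\mu\in\mathcal M_k$. The left side gives at least $0.8\,\delta$. The right side gives at most $0.2\,\delta$ from $A$ and at most $0.2\,\delta$ from its complement. This is a contradiction.
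\end{proof}

\end{document}
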